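# The $L^1$ norm of the Möbius and Liouville exponential sums is $X^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be the Möbius or the Liouville function. We prove unconditionally that $\int_0^1|\sum_{k\le X}f(k)e(k\alpha)|\,d\alpha\gg_\varepsilon X^{1/2-\varepsilon}$ for all $X\ge1$. The exponent is the conjectured one and is best possible. The previous best exponents were $1/4$ for all $X$ and, for the Liouville function, $1/3$ along a sequence.

## 1. Introduction

Throughout, $f\in\{\mu,\lambda\}$, $e(t)=e^{2\pi it}$, and
$$S_X(\alpha)=\sum_{k\le X}f(k)e(k\alpha),\qquad I_f(X)=\int_0^1|S_X(\alpha)|\,d\alpha .$$
Parseval's identity gives $I_f(X)\le X^{1/2}$. It is conjectured that $I_f(X)=X^{1/2-o(1)}$; see the introductions of [PR], [KLSW] and [BK]. The known lower bounds are as follows.

* Balog and Perelli [BP] obtained $X^{c/\log\log X}$.
* Balog and Ruzsa [BR] proved $I_\mu(X)\gg X^{1/6}$.
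* Pandey and Radziwiłł [PR] proved $I_f(X)\gg_\varepsilon X^{1/4-\varepsilon}$. They noted that nothing better was known even under GRH.
* Li, Sun and Wang [LSW] proved $I_\lambda(X)\gg X^{1/4}$.
* Krause, Li, Sun and Wang [KLSW] proved $I_\lambda(X)\ge X^{1/3-\varepsilon}$ for arbitrarily large $X$.

We prove the conjecture.

**Theorem 1.** *For $f\in\{\mu,\lambda\}$, every $\varepsilon>0$ and all $X\ge1$,*
$$I_f(X)\gg_\varepsilon X^{1/2-\varepsilon}.$$

By Hölder's inequality and Parseval's identity, it follows that $\int_0^1|S_X|^s=X^{s/2+o(1)}$ for every fixed $0<s\le2$.

For $0<\kappa\le1/4$, let $\mathrm Z(\kappa)$ be the statement that no Dirichlet $L$-function, including $\zeta$, vanishes in $\Re s>1-2\kappa$.

**Theorem 2.** *If $\mathrm Z(\kappa)$ holds, then there is $c=c(\kappa)$ such that, for all large $X$,*
$$I_f(X)\ge X^{1/2}\exp\big(-c(\log X)^{7/8}\big).$$

The main theorem of the preprint [O] is $\mathrm Z(1/16)$, which makes Theorem 2 unconditional. **Our proof of Theorem 1 does not use [O]:** if $\mathrm Z(\kappa)$ fails for every $\kappa$, we use zeros near the $1$-line instead. We do not decide whether $I_f(X)\gg X^{1/2}$.

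### Method and credit

Our argument has parallels with Bazin's method [B] for bounding exponential sums from below. That method has two parts.

1. A factorisation of the coefficients gives a Bombieri–Vinogradov theorem for exponential sums. Non-principal characters are negligible on average, so the sum at $b/q+\theta$ may be replaced by its mean over $b$.
2. At a prime denominator $p$, this mean is expressed through the sum of length $X/p$. One large value at frequency $0$ therefore produces large values at many frequencies $b/p$.

Our iterative step resembles the second principle, at arbitrary frequencies. If $g$ correlates with the sum of length $Y$, then $\sum_{p\asymp M}g(p\alpha)$ correlates with the sum of length $MY$. This spreads out the $L^2$ mass, unless the set of large values is nearly invariant under multiplication by ratios of primes.

The main new ingredient, Theorem 4, shows that such a set must have substantial density in a full system of major arcs, whose denominator may be almost as large as $X$. A mean-square form of the first principle, Proposition 7, then disposes of these arcs.

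Prime denominators and the case distinction according to zeros were used for this problem in [PR], and bilinear test functions in [KLSW]. Lifting frequencies modulo a product of many primes, and then using cycles to find rational approximations, is an idea of Matomäki, Radziwiłł and Tao [MRT]; see also Walsh [W].

## 2. Notation

We write $\mathbb T=\mathbb R/\mathbb Z$, $\|\alpha\|$ for the distance to the nearest integer, $c_q$ for the Ramanujan sum, and $\tau$ for the divisor function. A starred sum runs over reduced residues. Let $X$ be large, and put
$$\mathcal L=\log X,\qquad n=\lfloor\mathcal L^{1/8}\rfloor,\qquad M=\lfloor X^{1/n}\rfloor,\qquad m=\log M,\qquad \Delta=\mathcal L^{9/16}\log\mathcal L .$$
Then
$$X/2\le M^n\le X,\qquad m\asymp\mathcal L^{7/8},\qquad n^2\Delta=o(m),\qquad \mathcal L^{n}=M^{o(1)}.$$

Let $\mathcal P$ be the set of primes in $(M/4,M/2)$. Let $G_i=M^{-i}\mathbb Z/\mathbb Z$, and let $[\alpha]_i$ be the point of $G_i$ nearest to $\alpha$, with ties broken by a fixed rule. Put
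$$\mathfrak M(q,\Theta)=\{b/q+\theta:\ (b,q)=1,\ |\theta|\le\Theta\}\subset\mathbb T .$$

Fix a smooth function $W$ with $1_{[-1/2,1/2]}\le W\le1_{[-1,1]}$, and set
$$T_j(\alpha)=\sum_{k\ge1}f(k)W(k/M^j)e(k\alpha),\qquad K_j(\alpha)=\sum_{k\in\mathbb Z}W(k/M^j)e(k\alpha).$$
Poisson summation gives $\|K_j\|_1\ll1$. All implied constants are uniform in $j$.

## 3. Zeros near the $1$-line

The next result is essentially due to Pandey and Radziwiłł [PR], who wrote out the case $f=\lambda$. We include a proof covering both functions.

**Proposition 3.** *If $L(\rho,\chi)=0$ with $\beta=\Re\rho\in(3/4,1)$, then $I_f(X)\gg_{\chi,\rho}X^{\beta/2}/\log X$ for large $X$.*

*Proof.* Choose $\psi\in C_c^\infty((1/2,1))$ whose Mellin transform satisfies $\tilde\psi(\rho)\ne0$. Put
$$U(u)=\frac1{2\pi i}\int_{(2)}\tilde\psi(s)\frac{(s-1)L(s,\chi)}{s-\rho}u^{-s}\,ds .$$
The integrand is entire and decays rapidly in vertical strips. Shifting the contour to the right and to the left shows that $U$ extends to a smooth function on $\mathbb R$ supported in $[0,1]$.

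Let $E(s)=1$ if $f=\mu$, and $E(s)=L(2s,\chi^2)$ if $f=\lambda$. Shifting to $\Re s=2/3$ gives
$$A(y):=\sum_kf(k)\chi(k)U(k/y)=\frac1{2\pi i}\int_{(2)}\tilde\psi(s)\frac{s-1}{s-\rho}E(s)y^s\,ds=c'y^\rho+O(y^{2/3}),$$
with $c'\ne0$. For primes $\sqrt X/2<p\le\sqrt X$ we have
$$B_p:=\sum_kf(k)\chi(k)c_p(k)U(k/X)=-p\chi(p)A(X/p)-A(X)+O(\sqrt X).$$
Hence $|B_p|\gg X^{(1+\beta)/2}$. Summing over these primes, define
$$R(\alpha)=\sum_p\frac{\overline{B_p}}{|B_p|}\sum_k\chi(k)c_p(k)U(k/X)e(-k\alpha).$$

Expand $\chi$ and $c_p$ in additive characters. The reduced fractions $b/p$ are $1/X$-separated, and $\sum_kU(k/X)e(k\alpha)\ll X(1+X\|\alpha\|)^{-2}$. Thus $\|R\|_\infty\ll X$. On the other hand,
$$\int_{\mathbb T} S_XR=\sum_p|B_p|\gg X^{1+\beta/2}/\log X.\qquad\square$$

If $\mathrm Z(\kappa)$ fails for every $\kappa$, there are zeros with $\beta$ arbitrarily close to $1$, and Proposition 3 gives Theorem 1. Otherwise Theorem 1 follows from Theorem 2. It remains to prove Theorem 2.

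## 4. An inverse theorem for prime dilations

This section involves neither $f$ nor $L$-functions. Norms on finite sets use counting measure.

**Theorem 4.** *Let $3\le j\le n$ and $N=M^j$. Let $\Gamma\subset G_j$ satisfy $|\Gamma|\le N/M^3$ and*
$$|\Gamma\cap\mathfrak M(q,\Theta)|<M^{-1/2}q\Theta N\qquad\text{for all }q\ge1,\ \Theta\ge1/N. \tag{1}$$
*Then, for all nonnegative functions $t$ on $\Gamma$ and $\gamma$ on $G_{j-1}$,*
$$\sum_{x\in\Gamma}\sum_{p\in\mathcal P}t(x)\gamma([px]_{j-1})\le\mathcal L^{-3n}M\|t\|_2\|\gamma\|_2+\mathcal L\|t\|_1\|\gamma\|_\infty. \tag{2}$$

### 4.1. Two entropy lemmas

We use Shannon entropy $H$ and conditional mutual information $I(\cdot\,;\cdot\mid\cdot)$. Besides the chain rule and subadditivity, we need two standard facts.

* Gibbs' inequality: $H(A)+\mathbb E\log h(A)\le\log\sum_a h(a)$ for $h\ge0$.
* If $B_1,\dots,B_J$ are conditionally independent given $(A,A')$, then
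$$I(A;B_1,\dots,B_J\mid A')\le\sum_iI(A;B_i\mid A'). \tag{3}$$

An *edge of level $i$* is a triple $(x,p,y)\in G_i\times\mathcal P\times G_{i-1}$ with $\|px-y\|\le M^{1-i}$. Given $(x,p)$, there are at most three choices of $y$. The *defect* of a random edge $\mathbf e=(x,p,y)$ is
$$\delta(\mathbf e)=2m-H(\mathbf e\mid x)-H(\mathbf e\mid y)=2m+H(x)+H(y)-2H(\mathbf e).$$

**Lemma 5.** *Let $\mathbf e=(x,p,y)$ be a random edge of level $i$, where $2\le i\le n$. Suppose that $x$ takes at most $M^{i-1}$ values. Then*
$$H(p\mid x)+H(x\mid p,y)\le m+O(\log\mathcal L), \tag{4}$$
$$0\le m-H(p\mid y)\le\delta(\mathbf e)+O(\log\mathcal L). \tag{5}$$

*Proof.* Put $K=M^{i-1}$, $a(z)=\mathbb P(x=z)^{1/2}$ and $\hat a(k)=\sum_za(z)e(kz)$. Majorising by the Fejér kernel of order $\lfloor K/4\rfloor$ gives
$$\sum_{p\in\mathcal P}\ \sum_{\|p(z-z')\|\le2/K}a(z)a(z')\ll\frac1K\sum_{p\in\mathcal P}\sum_{|h|<K/4}|\hat a(ph)|^2\ll\mathcal LM. \tag{6}$$
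For the last step, note that $|\hat a(0)|^2\le K$. Each nonzero $k$ with $|k|<M^i/2$ has at most $\mathcal L$ divisors in $\mathcal P$, and $\sum_{|k|<M^i/2}|\hat a(k)|^2\le M^i$ by Parseval.

Let $x'$ be a conditionally independent copy of $x$ given $(p,y)$. Then $\|p(x-x')\|\le2/K$ and $\mathbb E\log(a(x)a(x'))=-H(x)$. Gibbs' inequality and (6) give
$$H(x,x',p)\le H(x)+m+O(\log\mathcal L).$$
On the other hand,
$$H(x,x',p)+\log3\ge H(x,x',p,y)\ge H(x)+H(p\mid x)+H(x\mid p,y).$$
This proves (4). Then (5) follows from $H(\mathbf e\mid x)\le H(p\mid x)+\log3$ and $H(\mathbf e\mid y)=H(p\mid y)+H(x\mid p,y)$. $\square$

A random triple $(x,p,r)\in\Gamma\times\mathcal P^2$ defines a *square*, with vertices
$$x,\qquad u=[rx]_{j-1},\qquad u'=[px]_{j-1},\qquad v=[pu]_{j-2}$$
and edges
$$\mathbf e_r=(x,r,u),\qquad \mathbf e_p=(x,p,u'),\qquad \mathbf e_p^*=(u,p,v),\qquad \mathbf e_r^*=(u',r,v).$$
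The last triple is an edge because
$$\|ru'-v\|\le\tfrac12(p+r)M^{1-j}+\tfrac12M^{2-j}\le M^{2-j}.$$
Each of $u,u'$ takes at most $|\Gamma||\mathcal P|\le M^{j-2}$ values. So Lemma 5 applies to all four edges, and all four defects are at least $-O(\log\mathcal L)$.

For a vertex $z$ of the square, let $I_z\ge0$ be the mutual information of the two edges at $z$, conditioned on $z$.

**Lemma 6.** *Every square satisfies*
$$\delta(\mathbf e_p)+\delta(\mathbf e_r^*)+2I_{u'}=\delta(\mathbf e_r)+\delta(\mathbf e_p^*)+2I_u, \tag{7}$$
$$\delta(\mathbf e_p^*)+\delta(\mathbf e_r^*)+2I_v\le\delta(\mathbf e_p)+\delta(\mathbf e_r)+2I_x+2m\,\mathbb P(p=r)+O(1). \tag{8}$$

*Proof.* If $\mathbf e,\mathbf e'$ meet at $z$ and have other endpoints $z_1,z_2$, the definitions give
$$\delta(\mathbf e)+\delta(\mathbf e')+2I_z=4m+H(z_1)+H(z_2)-2H(\mathbf e,\mathbf e').$$
At each of $x,u,u'$ we have $H(\mathbf e,\mathbf e')=H(x,p,r)$. Comparing $u$ with $u'$ gives (7).

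At $v$ we have $H(\mathbf e,\mathbf e')=H(x,p,r)-H(x\mid u,u',p,r)$. Suppose two values of $x$ are compatible with the same $(u,u',p,r)$. Their difference lies within $4/N$ of a multiple of $1/p$, and within $4/N$ of a multiple of $1/r$.

If $p\ne r$, both multiples vanish modulo $1$, since $8/N<1/(pr)$. There are then at most $9$ possible values of $x$. If $p=r$, there are at most $9M$. Hence
$$H(x\mid u,u',p,r)\le\log9+m\,\mathbb P(p=r).$$
Comparing $v$ with $x$ gives (8). $\square$

### 4.2. Proof of Theorem 4

Suppose that (2) fails.

**Step 1: an edge of small defect.** Discard all $x$ with $\sum_p\gamma([px]_{j-1})<\mathcal L\|\gamma\|_\infty$. The remaining part $\Sigma$ of the sum in (2) exceeds $\mathcal L^{-3n}M\|t\|_2\|\gamma\|_2$.

Choose a remaining edge $\mathbf e^0=(x,p,y)$, where $y=[px]_{j-1}$, with probability $t(x)\gamma(y)/\Sigma$. Given $x$, each prime has probability at most $1/\mathcal L$. Also
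$$H(\mathbf e^0)=\log\Sigma-\mathbb E\log t(x)-\mathbb E\log\gamma(y).$$
Gibbs' inequality for $t^2$ and $\gamma^2$ therefore gives
$$\delta_0:=\delta(\mathbf e^0)\le2\log\big(M\|t\|_2\|\gamma\|_2/\Sigma\big)\le6n\log\mathcal L .$$

**Step 2: making the prime almost independent of the point.** We construct a random pair $(x,p)\in\Gamma\times\mathcal P$ with
$$\delta(x,p,[px]_{j-1})\le O(\Delta),\qquad H(p\mid x)\ge m-O(\Delta). \tag{9}$$

Run a stationary Markov chain, starting from a copy $(z_0,s_0,y_0)$ of $\mathbf e^0$. Having reached $z_i$, draw $(z_i,s_i',y_{i+1})$ from the law of $\mathbf e^0$ conditioned on its first coordinate. Then draw $(z_{i+1},s_{i+1},y_{i+1})$ from that law conditioned on its last coordinate. Each of these edges has the law of $\mathbf e^0$.

We carry the initial prime $s_0$ along the chain, and put
$$\delta_i=\delta(z_i,s_0,[s_0z_i]_{j-1}).$$
The squares defined by $(z_i,s_0,s_i')$ and $(z_{i+1},s_0,s_{i+1})$ have the same edge
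$$\mathbf e_p^*=(y_{i+1},s_0,[s_0y_{i+1}]_{j-2}).$$
In the first square, $I_x=0$ and $\mathbb P(s_0=s_i')\le1/\mathcal L$. So (8) gives
$$\delta(\mathbf e_p^*)\le\delta_i+\delta_0+O(\log\mathcal L).$$
In the second square, $I_u=0$. So (7) gives
$$\delta_{i+1}\le\delta_0+\delta(\mathbf e_p^*)+O(\log\mathcal L).$$
Consequently $\delta_i\le O((i+1)n\log\mathcal L)$.

Let $k=\lceil\mathcal L^{7/16}\rceil$. Given $y_i$, the prime $s_i$ is independent of $s_1,\dots,s_{i-1}$. By (5),
$$H(s_1,\dots,s_k)\ge\sum_{i=1}^kH(s_i\mid y_i)\ge k\big(m-O(n\log\mathcal L)\big).$$
By subadditivity and stationarity,
$$H(s_1,\dots,s_k)\le H(z_k)+\sum_{i=1}^kH(s_i\mid z_k)\le\mathcal L+\sum_{i=0}^{k-1}H(s_0\mid z_i).$$
Both $\mathcal L/k$ and $kn\log\mathcal L$ are $O(\Delta)$. Hence $(x,p)=(z_i,s_0)$ satisfies (9) for some $i<k$.

**Step 3: a graph carrying many auxiliary primes.** Take $(x,p)$ as in (9). Let $r$ be a conditionally independent copy of $p$ given $x$, and form the square. Then $I_x=0$. Since
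$$m-O(\Delta)\le H(r\mid x,p)\le\log2+m\,\mathbb P(p\ne r),$$
we have $m\,\mathbb P(p=r)\ll\Delta$. Now (8) and (5) give
$$I_v\ll\Delta,\qquad H(p\mid v)\ge m-O(\Delta).$$
Moreover $H(p\mid u)\ge H(p\mid x,r)=H(p\mid x)\ge m-O(\Delta)$, so
$$I_u=H(p\mid u)-H(p\mid x,r)\ll\Delta.$$
Applying Lemma 5 to $\mathbf e_r$ gives
$$H(x\mid r,u)\ll\Delta,\qquad H(r\mid u,p)\ge H(r\mid u)-I_u\ge m-O(\Delta). \tag{10}$$

Put $J=40n$. Given $(u,p)$, draw conditionally independent copies $(x_i,r_i)$, $1\le i\le J$, of $(x,r)$. Set $u_i'=[px_i]_{j-1}$ and
$$\mathbf r=(r_i)_i,\qquad\mathbf u=(u,(x_i,r_i)_i),\qquad\mathbf v=(v,(u_i',r_i)_i).$$
By (3),
$$\begin{aligned}H(p\mid\mathbf u)&\ge H(p\mid u)-JI_u\ge m-O(n\Delta),\\ H(p\mid\mathbf v)&\ge H(p\mid v)-JI_v\ge m-O(n\Delta).\end{aligned} \tag{11}$$

Let $D=M\exp(-C_0n\Delta)$, where $C_0$ is a large absolute constant. Call an outcome $(\mathbf u,p,\mathbf v)$ *good* if the following hold, with the conditional probabilities evaluated at that outcome:

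* (a) the primes $r_1,\dots,r_J$ are distinct;
* (b) $\mathbb P(\mathbf u\mid\mathbf r)\ge X^{-11}$;
* (c) $\mathbb P(p\mid\mathbf u)\le1/(4D)$ and $\mathbb P(p\mid\mathbf v)\le1/(4D)$.

To treat (a), let $\pi_i=\mathbb P(r_i\in\{r_1,\dots,r_{i-1}\})$. By (10),
$$m-O(\Delta)\le H(r_i\mid u,p,r_1,\dots,r_{i-1})\le\log(2J)+(1-\pi_i)m.$$
So (a) fails with probability $O(n\Delta/m)=o(1)$.

By (10) again, $H(\mathbf u\mid\mathbf r)\le\mathcal L+O(n\Delta)\le1.1\mathcal L$. By Markov's inequality, (b) fails with probability at most $0.1$.

Let $\pi$ be either probability in (c). Then $\mathbb E\log(M\pi)\ll n\Delta$ by (11), and $\mathbb E(M\pi)^{-1}\le1$. Hence $\mathbb E\max(0,\log(M\pi))\ll n\Delta$. For large $C_0$, each half of (c) fails with probability at most $0.1$.

Thus the good outcomes have total probability greater than $1/2$. View them as the edges of a bipartite graph, with *upper* vertices $\mathbf u$, *lower* vertices $\mathbf v$ and *labels* $p$. Weight all edges and vertices by their original probabilities.

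Repeatedly delete any vertex whose remaining edges weigh less than a quarter of that vertex. This removes edges of total weight at most $1/2$, so some edges survive. Edges preserve $\mathbf r$, so we may restrict to one surviving value of $\mathbf r$. We obtain a nonempty graph in which:

* $r_1,\dots,r_J$ are fixed and distinct;
* there are at most $X^{11}$ upper vertices, by (b);
* every vertex meets at least $D$ distinct labels, by (c).

We record a count of walks. Consider a subgraph in which every vertex meets at least $D/2$ labels, an upper vertex $\mathbf u_0$ in it, and an integer $k\le26n$. Take walks $\mathbf u_0,\mathbf v_1,\mathbf u_1,\dots,\mathbf v_k,\mathbf u_k$ whose labels $p_1,p_1',\dots,p_k,p_k'$ are all distinct. Put $a=\prod p_i$ and $a'=\prod p_i'$. These integers are coprime and at most $M^k$. The number of distinct pairs $(a,a')$ that occur is at least
$$(D/4)^{2k}/k!^2\ge M^{2k-1/4}, \tag{12}$$
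because $n^2\Delta=o(m)$.

**Step 4: attaching a rational number to each vertex.** Let $Q=r_1\cdots r_J$, so that $Q\ge X^{39}$.

For an upper vertex, let $\tilde x_i\in\mathbb T$ be the solution of $r_i\tilde x_i=u$ nearest to $x_i$. For a lower vertex, let $\tilde u_i$ be the solution of $r_i\tilde u_i=v$ nearest to $u_i'$. Then
$$\|\tilde x_i-x_i\|\le2/N,\qquad\|\tilde u_i-u_i'\|\le4M/N.$$
There are points $\xi(\mathbf u),\xi(\mathbf v)\in\mathbb T$ such that
$$(Q/r_i)\xi(\mathbf u)=\tilde x_i,\qquad(Q/r_i)\xi(\mathbf v)=\tilde u_i\qquad(1\le i\le J).$$
Indeed, start from any solution of $Q\xi=u$, or of $Q\xi=v$, and add a multiple of $1/Q$ chosen by the Chinese remainder theorem.

Along an edge, write $pu-v\equiv\nu\pmod 1$ with $|\nu|\le M^2/(2N)$. The point $p\tilde x_i-\tilde u_i-\nu/r_i$ is a multiple of $1/r_i$ and has norm at most $8M/N<1/r_i$. It therefore vanishes. Since the integers $Q/r_i$ have greatest common divisor $1$,
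$$p\,\xi(\mathbf u)-\xi(\mathbf v)=\nu/Q\quad\text{in }\mathbb T. \tag{13}$$

Apply (12) with $k=6n$, starting from any upper vertex $\mathbf u_0$. Telescoping (13) along a walk gives
$$\|a\xi(\mathbf u_0)-a'\xi(\mathbf u_k)\|\le M^k/(2Q).$$
As $M^{12n-1/4}>X^{11}$, two different pairs $(a,a')$ and $(b,b')$ lead to the same endpoint. Then $d=|ab'-a'b|$ satisfies $1\le d\le X^{12}$ and $\|d\xi(\mathbf u_0)\|\le X^{12}/Q$. So at every upper vertex we may write
$$\xi(\mathbf u)=\beta(\mathbf u)+\epsilon(\mathbf u),$$
where $\beta(\mathbf u)\in\mathbb Q/\mathbb Z$ has denominator at most $X^{12}$, and $\epsilon(\mathbf u)$ is real with $|\epsilon(\mathbf u)|\le X^{12}/Q$.

For an edge $(\mathbf u,p,\mathbf v)$, put $\beta(\mathbf v)=p\beta(\mathbf u)$ and $\epsilon(\mathbf v)=p\epsilon(\mathbf u)-\nu/Q$. Then $\xi(\mathbf v)=\beta(\mathbf v)+\epsilon(\mathbf v)$ and $|\epsilon(\mathbf v)|\le X^{-26}$. Distinct fractions with denominators at most $X^{12}$ are $X^{-24}$-separated. Hence $\beta(\mathbf v)$ and $\epsilon(\mathbf v)$ do not depend on the edge chosen.

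Finally set $\rho=(Q/r_1)\beta\in\mathbb Q/\mathbb Z$ and $\theta=(Q/r_1)\epsilon\in\mathbb R$. At upper vertices,
$$\|x_1-\rho(\mathbf u)-\theta(\mathbf u)\|\le2/N,\qquad|\theta(\mathbf u)|\le X^{12}. \tag{14}$$
Along edges,
$$\rho(\mathbf v)=p\rho(\mathbf u),\qquad|p\theta(\mathbf u)-\theta(\mathbf v)|\le2M/N. \tag{15}$$

**Step 5: many points of $\Gamma$ with one denominator.** Let $q\le X^{12}$ be the largest reduced denominator of any $\rho(\mathbf u)$. Keep only the vertices at which $\rho$ has denominator $q$.

A retained upper vertex loses only the labels dividing $q$, of which there are at most $\mathcal L$. A retained lower vertex loses none, since the denominators of its neighbours are multiples of $q$, and so equal $q$. Hence (12) applies to this subgraph.

Take $k=26n$, fix $\mathbf u_0$, and write $\theta_0=\theta(\mathbf u_0)$. By (12), some $a'$ occurs with at least $M^{k-1/4}$ values of $a$. Fix this $a'$, and one walk for each such $a$. By (15),
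$$|\theta(\mathbf u_i)-(p_i/p_i')\theta(\mathbf u_{i-1})|\le16/N,$$
and $p_i/p_i'\le2$. Put $h=2^{k+4}/N$ and $\Theta=2^k|\theta_0|+h$. By (14) and (15), the coordinate $x_1\in\Gamma$ of the endpoint $\mathbf u_k$ satisfies
$$x_1=\rho(\mathbf u_k)+z,\qquad|z-\theta_0a/a'|\le h,\qquad a'\rho(\mathbf u_k)=a\rho(\mathbf u_0)$$
for some real $z$. In particular $|z|\le\Theta$ and $x_1\in\mathfrak M(q,\Theta)$.

Given $x_1$, there are at most $1+2q\Theta$ choices of $z$. Each choice determines $\rho(\mathbf u_k)$, and hence $a$ modulo $q$. It also confines $a$ to an interval of length at most
$$\frac{2M^kh}{\max(h,|\theta_0|)}\ll\frac{4^kM^k}{\Theta N}.$$
Since $q\Theta N\ll2^kX^{25}\le M^k$, each $z$ accounts for $O(4^kM^k/(q\Theta N))$ values of $a$. Therefore
$$|\Gamma\cap\mathfrak M(q,\Theta)|\gg4^{-k}M^{-1/4}N\min(q\Theta,1).$$
Here $4^k=M^{o(1)}$. This contradicts (1) if $q\Theta\le1$, and contradicts $|\Gamma|\le N/M^3$ otherwise. $\square$

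## 5. The major arcs

From now on assume $\mathrm Z(\kappa)$, and let implied constants depend on $\kappa$. Put $C=\lceil1/\kappa\rceil\ge4$. Fix a nonzero smooth function $w\ge0$ supported in $(1/4,1/2)$.

We use two standard consequences of $\mathrm Z(\kappa)$. First, for $\chi$ modulo $q$ and $t\in\mathbb R$,
$$\sum_pw\Big(\frac pM\Big)\frac{\chi(p)\log p}{p^{1/2-it}}-1_{\chi=\chi_0}\int w\Big(\frac uM\Big)\frac{du}{u^{1/2-it}}\ll M^{1/2-\kappa}\log(q(2+|t|)). \tag{16}$$
Indeed, the partial fraction formula [D, Chapters 15–16] gives $L'/L(s,\chi)\ll\log(q(2+|\Im s|))$ on $\Re s=1-\kappa$. Mellin inversion and a shift to this line give (16), with prime powers contributing $O(1)$.

Second, $\sum_{k\le x}f(k)\ll x^{1-\kappa}$, by Littlewood's argument [T, §§14.2, 14.25]. It follows that $\sum_{l\le x}f(dl)\ll\tau(d)x^{1-\kappa}$. This is immediate for $\lambda$. For $\mu$, use
$$\mu(l)1_{(l,d)=1}=\sum_{ab=l,\ a\mid d^\infty}\mu(b).$$
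Since $c_q(k)=\sum_{d\mid(q,k)}d\mu(q/d)$, we obtain
$$\sum_{k\le x}f(k)c_q(k)\ll\tau(q)^2q^\kappa x^{1-\kappa}. \tag{17}$$

**Proposition 7.** *Let $3\le j\le n$, $N=M^j$, $Y=N/M$ and $V=Y^{1/2}M^C$. Let $g$ be a trigonometric polynomial with frequencies in $[-Y,Y]$, such that $\|g\|_2^2\le Y$ and $\|g\|_\infty\ll V$. Put*
$$F(\alpha)=\sum_pw(p/M)(\log p)\,g(p\alpha). \tag{18}$$
*Let $\mathcal Q$ be a finite set of positive integers, and let $\Theta_q\ge1/N$ satisfy*
$$\sigma:=\sum_{q\in\mathcal Q}q\Theta_q\ll M^{1/2-2C}.$$
*Then there is a measurable $\omega:\mathbb T\to[0,1]$, equal to $1$ on each $\mathfrak M(q,\Theta_q/2)$, such that*
$$\int_{\mathbb T}\omega\,T_j\overline F\ll\mathcal LNM^{-\kappa}.$$

*Proof.* Note that $V^2\sigma\ll YM^{1/2}$ and $\sum_{q\in\mathcal Q}q\le\sigma N\le X$.

**Overlaps.** Let
$$\mathcal N=\sum_q1_{\mathfrak M(q,\Theta_q)},\qquad\mathcal N'=\sum_q1_{\mathfrak M(q,M\Theta_q)}.$$
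In either family, arcs with the same denominator are disjoint. For $q\ne q'$, a difference of reduced fractions $b/q-b'/q'$ is a nonzero multiple of $1/\operatorname{lcm}(q,q')$, and each value occurs at most $\gcd(q,q')$ times. Hence at most $2qq'(\Theta_q+\Theta_{q'})$ pairs of arcs of the first family meet, and
$$|\mathfrak M(q,\Theta_q)\cap\mathfrak M(q',\Theta_{q'})|\le8qq'\Theta_q\Theta_{q'}.$$
The same argument applies to the second family, so
$$\int\mathcal N(\mathcal N-1)\ll\sigma^2,\qquad\int\mathcal N'(\mathcal N'-1)\ll M^2\sigma^2. \tag{19}$$
Since $\mathcal N'\le1+\mathcal N'(\mathcal N'-1)$,
$$\int\mathcal N'|g|^2\ll Y+V^2M^2\sigma^2\ll Y. \tag{20}$$

**One denominator.** Write $\Theta=\Theta_q$, and define
$$g_q(\theta)=\frac1{\varphi(q)}\sum_b^*g(b/q+\theta),\qquad F_q(\theta)=\int w(u/M)g_q(u\theta)\,du.$$
We claim that
$$\sum_b^*\int_{-\Theta}^{\Theta}|F(b/q+\theta)-F_q(\theta)|^2\,d\theta\ll\mathcal L^2M^{1-2\kappa}\int_{\mathfrak M(q,M\Theta)}|g|^2+\mathcal L^2V^2q\Theta. \tag{21}$$

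The primes dividing $q$ contribute $O(\mathcal LV)$ to $F$, which is covered by the last term. For the other primes we treat $\theta>0$; negative $\theta$ is handled identically.

On $(\mathbb Z/q\mathbb Z)^\times\times(0,\infty)$, put $h(b,\theta)=g(b/q+\theta)W(\theta/(M\Theta))$. For $\theta\le\Theta$, the quantity to be estimated equals
$$Bh(b,\theta):=\sum_{p\nmid q}w(p/M)(\log p)h(pb,p\theta)-\frac1{\varphi(q)}\sum_{b'}^*\int w(u/M)h(b',u\theta)\,du.$$
Under the transform
$$\tilde h(\chi,t)=\sum_b^*\overline{\chi(b)}\int_0^\infty h(b,\theta)\theta^{-1/2-it}\,d\theta,$$
the operator $B$ becomes multiplication by the left side of (16). This multiplier is $\ll M^{1/2-\kappa}(\mathcal L+|t|X^{-2})$. The transform of $\theta\partial_\theta h$ is $-(1/2-it)\tilde h$. Plancherel's theorem therefore gives
$$\|Bh\|_2^2\ll M^{1-2\kappa}\big(\mathcal L^2\|h\|_2^2+X^{-4}\|\theta\partial_\theta h\|_2^2\big).$$
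By Bernstein's inequality, $\theta\partial_\theta h\ll YV$. Its support has measure at most $qM\Theta$. This proves (21).

**Summing over denominators.** On $\mathfrak M(q,\Theta_q)$ define
$$\omega_q(b/q+\theta)=W(\theta/\Theta_q),\qquad\Psi_q(b/q+\theta)=\Phi_q(\theta):=W(\theta/\Theta_q)F_q(\theta),$$
and extend both functions by zero. Put $\omega=\min(1,\sum_q\omega_q)$ and $\Psi=\sum_q\Psi_q$.

Where $\mathcal N=1$ we use (21). Where $\mathcal N\ge2$ we use $|\omega F-\Psi|\ll\mathcal NMV$. With (19) and (20), this gives
$$\|\omega F-\Psi\|_2^2\ll\mathcal L^2M^{1-2\kappa}Y+\mathcal L^2V^2\sigma+M^2V^2\sigma^2\ll\mathcal L^2NM^{-2\kappa}.$$
As $\|T_j\|_2^2\le N$, it remains only to bound $\int T_j\overline\Psi$.

**The main term.** For $\theta\ne0$,
$$F_q(\theta)=|\theta|^{-1}\int w\big(z/(M\theta)\big)g_q(z)\,dz.$$
Hence $\Phi_q^{(i)}(\theta)\ll MV|\theta|^{-i}$ for $0\le i\le3$. It follows that $\hat\Phi_q(x)=\int\Phi_q(\theta)e(-x\theta)\,d\theta$ satisfies
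$$\hat\Phi_q^{(i)}(x)\ll MV\min(\Theta_q,1/x)^{i+1}\qquad(x>0,\ i=0,1).$$
The bound with $\Theta_q$ is trivial. For the other, split the integral using $W(x\theta)$, and integrate by parts three times in the piece away from $0$.

Since $\Theta_q\ge1/N$, the derivative of $W(x/N)\hat\Phi_q(x)$ is also $\ll MV\min(\Theta_q,1/x)^2$. Partial summation and (17) give
$$\begin{aligned}\int T_j\overline{\Psi_q}&=\sum_{k\ge1}f(k)c_q(k)W(k/N)\overline{\hat\Phi_q(k)}\\&\ll MV\tau(q)^2q^\kappa\int_0^\infty x^{1-\kappa}\min(\Theta_q,1/x)^2\,dx\ll MV\tau(q)^2\sigma^\kappa.\end{aligned}$$
By Cauchy–Schwarz,
$$\sum_{q\in\mathcal Q}\tau(q)^2\le\Big(\sum_{q\in\mathcal Q}q\Big)^{1/2}\Big(\sum_{q\le X}\frac{\tau(q)^4}q\Big)^{1/2}\ll(\sigma N)^{1/2}\mathcal L^8.$$
Finally $\sigma^\kappa\ll M^{-15/8}$, because $C\kappa\ge1$ and $\kappa\le1/4$. Therefore
$$\int T_j\overline\Psi\ll NM^{3/4}\sigma^\kappa\mathcal L^8\ll N/M.\qquad\square$$

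## 6. Proof of Theorem 2

We prove by induction that
$$\int_{\{|T_j|\le M^{j/2+C}\}}|T_j|^2\ge\mathcal L^{-2j}M^j\qquad(2\le j\le n). \tag{22}$$
For $j=2$ the domain of integration is all of $\mathbb T$, and $\|T_2\|_2^2\gg M^2$. Let $j\ge3$, assume (22) for $j-1$, and let $N,Y,V$ be as in Proposition 7.

**The test function.** Put $g_0=T_{j-1}1_{\{|T_{j-1}|\le V\}}$, and write $\|g_0\|_2^2=\eta Y$. Then $\mathcal L^{-2(j-1)}\le\eta\le1$. Let
$$g=g_0*K_{j-1}-\hat g_0(0).$$
This has frequencies in $[-Y,Y]\setminus\{0\}$, and
$$\|g\|_\infty\ll V,\qquad\|g\|_2^2\le\eta Y,\qquad\sum_{k\ge1}f(k)\overline{\hat g(k)}=\int T_{j-1}\overline{g_0}=\eta Y.$$

For $p\in\mathcal P$ and $1\le k\le Y$ we have $W(pk/N)=1$. Also $f(pk)=-f(k)$ unless $p\mid k$. By Cauchy–Schwarz on the terms with $p\mid k$,
$$\int T_j(\alpha)\overline{g(p\alpha)}\,d\alpha=\sum_{k\ge1}f(pk)\overline{\hat g(k)}=-\eta Y+O(YM^{-1/2}).$$
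Define $F$ by (18). Since $\eta=M^{-o(1)}$, the prime number theorem gives
$$\Big|\int T_j\overline F\Big|\gg\eta N. \tag{23}$$
By Parseval and Cauchy–Schwarz,
$$\|F\|_2^2\ll\sum_{0<|k|\le N}\Big(\sum_{p\mid k}\log p\Big)\sum_{\substack{p\in\mathcal P\\p\mid k}}(\log p)|\hat g(k/p)|^2\ll\mathcal L\eta N. \tag{24}$$

**The large values.** Let $E=\{|T_j|>N^{1/2}M^C\}$ and $\Gamma_0=\{[\alpha]_j:\alpha\in E\}$. For $x\in\Gamma_0$ and $y\in G_{j-1}$, put
$$t(x)=\sup_{\|\alpha-x\|\le1/N}|T_j(\alpha)|,\qquad\gamma(y)=\sup_{\|\alpha-y\|\le1/Y}|g(\alpha)|.$$
On an arc $A$, any trigonometric polynomial $P$ satisfies
$$\sup_A|P|^2\le|A|^{-1}\int_A|P|^2+2\int_A|PP'|.$$
Summing over arcs gives $\|t\|_2\ll N$ and $\|\gamma\|_2\ll Y$. Clearly $\|\gamma\|_\infty\ll V$. As $t>N^{1/2}M^C$ on $\Gamma_0$,
$$|\Gamma_0|\ll NM^{-2C},\qquad\|t\|_1\ll N^{3/2}M^{-C}.$$

As long as some $\mathfrak M(q,\Theta)$ with $\Theta\ge1/N$ contains at least $M^{-1/2}q\Theta N$ remaining points of $\Gamma_0$, select it and remove those points. This process ends with a set $\Gamma$ satisfying the hypotheses of Theorem 4. The selected pairs satisfy
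$$\sum q\Theta\le M^{1/2}|\Gamma_0|/N\ll M^{1/2-2C}.$$

For each selected $q$, let $\Theta_q$ be four times the largest $\Theta$ selected with it. Proposition 7 supplies $\omega$ with
$$\int\omega\,T_j\overline F=o(\eta N). \tag{25}$$

If $\alpha\in E$ and $x=[\alpha]_j$ was removed, then $\omega(\alpha)=1$. Otherwise $x\in\Gamma$, and $\|p\alpha-[px]_{j-1}\|\le1/Y$ for all $p\in\mathcal P$. Theorem 4 therefore gives
$$\begin{aligned}\int_E(1-\omega)|T_jF|&\ll\frac{\mathcal L}N\sum_{x\in\Gamma}\sum_{p\in\mathcal P}t(x)\gamma([px]_{j-1})\\&\ll\mathcal L^{1-3n}N+\mathcal L^2NM^{-1/2}=o(\eta N).\end{aligned} \tag{26}$$

**Closing the induction.** By (23), (25) and (26),
$$\int_{\mathbb T\setminus E}|T_jF|\gg\eta N.$$
Cauchy–Schwarz and (24) now give $\int_{\mathbb T\setminus E}|T_j|^2\gg\eta N/\mathcal L$. The implied constant does not depend on $j$. So for large $X$ this integral is at least $\eta N/\mathcal L^2\ge\mathcal L^{-2j}N$, which proves (22).

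Since $M^n\le X$, we have $T_n=S_X*K_n$. Using (22) with $j=n$,
$$I_f(X)\gg\|T_n\|_1\ge\frac{\mathcal L^{-2n}M^n}{M^{n/2+C}}\gg X^{1/2}M^{-C-1}.$$
As $\log M\ll(\log X)^{7/8}$, this proves Theorem 2. Together with Proposition 3, it proves Theorem 1. $\blacksquare$

## References

[BP] A. Balog and A. Perelli, *On the $L^1$ mean of the exponential sum formed with the Möbius function*, J. London Math. Soc. (2) 57 (1998), 275–288.

[BR] A. Balog and I. Z. Ruzsa, *On the exponential sum over $r$-free integers*, Acta Math. Hungar. 90 (2001), 219–230.

[B] P. Bazin, *A Bombieri–Vinogradov theorem for exponential sums over products of $k$ primes*, arXiv:2607.15137.

[BK] P. Bazin and O. Klurman, *The inverse Littlewood problem for multiplicative functions*, arXiv:2611.24117.

[D] H. Davenport, *Multiplicative Number Theory*, 3rd ed., Springer, 2000.

[KLSW] B. Krause, J. Li, Y.-C. Sun and H. Wang, *On the lower bound for the $L^1$ norm of Liouville exponential sums. II*, arXiv:2611.10790.

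[LSW] J. Li, Y.-C. Sun and H. Wang, *On the lower bound for the $L^1$ norm of Liouville exponential sums. I*, arXiv:2611.03589.

[MRT] K. Matomäki, M. Radziwiłł and T. Tao, *Fourier uniformity of bounded multiplicative functions in short intervals on average*, Invent. Math. 220 (2020), 1–58.

[O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, 30 September 2026.

[PR] M. Pandey and M. Radziwiłł, *$L^1$ means of exponential sums with multiplicative coefficients. I*, Compos. Math. 162 (2026), 1247–1255; arXiv:2307.10329.

[T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford University Press, 1986.

[W] M. N. Walsh, *Local uniformity through larger scales*, arXiv:2102.05564.
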